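\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\theoremstyle{plain}
\newtheorem{Prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title{Mean Field Limit and Propagation of Chaos for\\ Vlasov Systems with Sub-Coulomb Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Vlasov equation from deterministic Newton dynamics in dimension three for forces of size $|x|^{-\alpha}$, where $\alpha$ is arbitrarily close to the Coulomb exponent $2$. There is no cutoff, no noise and no sign condition. The result holds until the characteristics of the limit develop conjugate points, hence always on a fixed time interval, and for all times if the coupling is weak. The particles follow the characteristics with mean error $N^{-1/2+\eps}$, and the marginals converge in $L^1$. The main step is a bound, valid at all scales, on the joint density of the parameters of any fixed number of close encounters.
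\end{abstract}

\tableofcontents

\section{Introduction}
We study $N$ point particles with positions $X_i\in\R^3$ and velocities $V_i\in\R^3$, which move according to
\begin{equation}\label{ODE}
\dot X_i=V_i,\qquad \dot V_i=\frac1N\sum_{j\ne i}K(X_i-X_j),\qquad i=1,\dots,N.
\end{equation}
The force $K$ is $C^2$ away from the origin and satisfies, for some $1<\alpha<2$,
\begin{equation}\label{K}
|\nabla^nK(x)|\le C_K\,|x|^{-\alpha-n},\qquad n=0,1,2.
\end{equation}
The main examples are the Riesz forces $\pm x/|x|^{\alpha+1}$, but $K$ need not be odd or a gradient. The expected limit as $N\to\infty$ is the Vlasov equation
\begin{equation}\label{PDE}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K\star\rho,\qquad \rho=\int f\ud v .
\end{equation}
Jabin and Wang \cite{JW} proved strong propagation of chaos for bounded forces. Our aim is to obtain this conclusion for every singularity below the Coulomb one, $\alpha=2$.

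{\bf Notations}: We write $Z_i=(X_i,V_i)$, $z_i=(x_i,v_i)=Z_i(0)$ and $z=(z_1,\dots,z_N)$. For any family $(\xi_i)$ we put $\xi_{ij}=\xi_i-\xi_j$, and $\xi_g=\xi_{ij}$ for a pair $g=\{i,j\}$ with $i<j$. The norm $\|\cdot\|$ is the supremum over the time interval under consideration. The constants $C,c>0$ may depend on $K$, $f$, $T$ and $\eps$, but not on $N$, which is always taken large.

\subsection{The particle system and its law}
The $z_i$ are independent with a common probability density $f^0\in C^2_c(\R^6)$. We only use that $f^0$ has compact support and that $\sqrt{f^0}$ is Lipschitz. The latter follows from Glaeser's inequality $|\nabla f^0|^2\le2\|\nabla^2f^0\|_\infty f^0$.

System \eqref{ODE} has a unique maximal collision-free solution, and its flow preserves Lebesgue measure. We denote by $f_N(t)$ the density of $(Z_1(t),\dots,Z_N(t))$ on the event that this solution exists up to time $t$, and by $f_{N,n}(t)$ its marginal in the first $n$ particles. No continuation through collisions will be needed.

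\subsection{The Vlasov equation. Conjugate points}
A \emph{regular solution} of \eqref{PDE} on $[0,T]$ is a continuous, compactly supported solution with $f(0)=f^0$. Since $\nabla K\in L^1_{loc}$, the fields $E$ and $\nabla E$ are then bounded and uniformly continuous, and $f$ is constant along the characteristics $\ddot{\bar X}=E(t,\bar X)$. We denote by $\bar Z_i=(\bar X_i,\bar V_i)$ the characteristic which starts from $z_i$. The $\bar Z_i(t)$ are independent with law $f(t)$.

A \emph{Jacobi field} along a characteristic $\bar X$ is a solution of $\ddot\xi=\nabla E(t,\bar X(t))\,\xi$. We say that $f$ has \emph{no conjugate points} on $[0,T]$ if, along every characteristic issued from $\operatorname{supp}f^0$, a nonzero Jacobi field vanishes at most once on $[0,T]$.

\begin{Prop}\label{conj}
Assume \eqref{K} and let $f^0$ be as above.

i) A regular solution exists for some $T>0$. It has no conjugate points on $[0,T]$ whenever $T^2\|\nabla E\|_\infty<\pi^2$.

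ii) If $C_K$ is small enough, depending on $f^0$ and $\alpha$, then for every $T>0$ there is a regular solution without conjugate points on $[0,T]$.
\end{Prop}
The proof uses standard arguments and is given in the appendix.

\subsection{Main result}
Throughout the paper,
\[
\beta=2-\alpha\in(0,1),\qquad \kappa=\beta^2/400 .
\]

\begin{theorem}[Propagation of chaos]\label{chaos}
Assume \eqref{K}, and let $f$ be a regular solution without conjugate points on $[0,T]$. For every $\eps>0$ there is $C$ such that, for all $1\le n\le N$,
\[
\sup_{t\in[0,T]}\|f_{N,n}(t)-f(t)^{\otimes n}\|_{L^1}\le C\big(N^{-\kappa/2}+\sqrt n\,N^{-1/6+\eps}\big).
\]
\end{theorem}

Let us comment on the statement.
\begin{itemize}
\item By Proposition \ref{conj}, it applies to all data $f^0$ and all kernels \eqref{K} on a time interval independent of $N$. It applies on every interval when the coupling constant $C_K$ is small. This smallness is also independent of $N$.
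\item It comes from a comparison of trajectories, Theorem \ref{traj} below. That theorem gives the mean field limit at the rate $N^{-1/2+\eps}$, which is the size of the sampling fluctuations up to the factor $N^\eps$.
\item The full conjecture is the same conclusion for $\alpha=2$ and on the whole interval of regularity of $f$. We prove neither of these two extensions. Subsection \ref{scaling} shows where $\alpha<2$ is used. The absence of conjugate points is used only in Lemma \ref{geometry}.
\end{itemize}

For Lipschitz forces the mean field limit goes back to \cite{BH,Do}. Hauray and Jabin \cite{HJ1,HJ2} treated singularities of the type \eqref{K} with $\alpha<1$, and Grass \cite{Gr} went up to $\alpha=4/3$. After the entropy method of \cite{JW} for bounded forces, Bresch, Duerinckx and Jabin \cite{BDJ} reached $K\in L^2_{loc}$ by duality, which means $\alpha<3/2$ here. Duerinckx and Jabin \cite{DJ} extended that method and obtained the Coulomb case in dimension two. In dimension three their condition reads
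\[
\alpha<\frac32+\frac{19-\sqrt{265}}{16}\approx1.67,
\]
which to our knowledge was the best range for \eqref{ODE} with general smooth data.

Stronger singularities have been reached by modifying the dynamics. Nam and Nguyen \cite{NN} cover all $\alpha<2$ in the presence of a velocity diffusion $N^{-a}$ with $a<1$, and obtain weak convergence without a rate. They state as open problems the deterministic case in dimension three and quantitative estimates. Theorem \ref{chaos} answers both for the kernels \eqref{K}, up to the first conjugate time. With a fixed diffusion, the repulsive Coulomb case is known for short times \cite{BJS,FW}. With a cutoff, the Coulomb case is known for cutoff radii $N^{-1/3+\eps}$ \cite{LP} and $N^{-5/12+\eps}$ \cite{FP}. The results of \cite{JW,BDJ,DJ,NN} require no derivative of $K$ and no condition on conjugate points, so they are not contained in ours.

Several ingredients below are borrowed. The probabilistic comparison with independent characteristics follows \cite{BP,LP}. The separate treatment of the few particles which have close or slow encounters appears in \cite{Gr,FP}. The use of collision parameters along a tree as coordinates comes from Lanford's work on hard spheres \cite{La}. The passage to $L^1$ by relative entropy is as in \cite{JW}. The new ingredient is the density bound of Theorem \ref{density}.

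\subsection{From the trajectories to Theorem \ref{chaos}}
\begin{theorem}\label{traj}
Under the assumptions of Theorem \ref{chaos}, with probability at least $1-CN^{-\kappa/2}$, the solution of \eqref{ODE} exists on $[0,T]$ and
\begin{equation}\label{trajest}
\frac1N\sum_{i=1}^N\|Z_i-\bar Z_i\|\le CN^{-1/2+\eps},\qquad \max_i\|Z_i-\bar Z_i\|\le CN^{-\beta/5}.
\end{equation}
\end{theorem}
Section \ref{main} is devoted to this theorem. We first deduce Theorem \ref{chaos} from it.

\begin{proof}[Proof of Theorem \ref{chaos}]
Let $G$ be the event in Theorem \ref{traj}, and let $g_N$ be the density of the particles at time $t$ conditioned on $G$. It is symmetric and $\|g_N-f_N(t)\|_{L^1}\le2\,\PP(G^c)$. Since the flow preserves volume, on $G$ we have
\[
g_N(Z_1(t),\dots,Z_N(t))=\PP(G)^{-1}\prod_if(t,\bar Z_i(t)).
\]
Let $B$ be a ball containing the $1$-neighborhood of the supports of all $f(t)$, and set $\tilde f=(f(t)+\theta\one_B)/(1+\theta|B|)$. As $\sqrt{f(t)}$ is Lipschitz, $\log(f(t)+\theta)$ has Lipschitz constant at most $C\theta^{-1/2}$. Hence \eqref{trajest} gives
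\[
\frac1N\int g_N\log\frac{g_N}{\tilde f^{\otimes N}}\le C\big(N^{-1}+\theta+\theta^{-1/2}N^{-1/2+\eps}\big)\le CN^{-1/3+\eps}
\]
for $\theta=N^{-1/3}$. By superadditivity, the relative entropy of $g_{N,n}$ with respect to $\tilde f^{\otimes n}$ is at most $CnN^{-1/3+\eps}$. We conclude by the Csisz\'ar--Kullback--Pinsker inequality and by $\|\tilde f^{\otimes n}-f(t)^{\otimes n}\|_{L^1}\le\min(2,Cn\theta)\le C\sqrt{n\theta}$.
\end{proof}

\subsection{The scaling of close encounters}\label{scaling}
Two particles passing at distance $y$ with a relative speed of order one exchange a momentum of order $N^{-1}y^{1-\alpha}$. The derivative of this quantity in $y$ is of order $N^{-1}y^{-\alpha}$. Among all pairs, the smallest $y$ should be about $1/N$. For $\alpha<2$ all deflections are then small, but a single encounter can amplify an error by $N^{\alpha-1}$. Moreover $X_i-\bar X_i$ is of order $N^{-1/2}$, so the characteristics do not tell us which of these encounters occur.

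We therefore use the relative states at close encounters as coordinates, in place of part of the initial data. A perturbation which keeps these coordinates fixed is not amplified. If we do this for \emph{all} close encounters at once, the whole system becomes stable. Stability yields the density bound, and the density bound shows in turn that the encounters remain sparse enough to serve as coordinates.

We now fix the scales. We may assume $0<\eps\le\kappa/20$. Set
\begin{equation}\label{scales}
p=N^{-2\kappa},\quad r=N^{-\beta/100},\quad b=N^{-1/2-\kappa},\quad \ell=N^{-1/2+\eps},\quad \delta=p^{3/4}N^\eps .
\end{equation}
Then
\begin{equation}\label{relations}
r^\beta=p^2,\quad Nb^2=p,\quad pN^{3\eps}\le\delta,\quad pN^{3\eps}\ell\le N^{-1/2},\quad \delta\ell/b\le N^{-\kappa/4}.
\end{equation}
Let $\chi$ be a smooth cutoff, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Define
\[
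K^\sharp=\chi(\cdot/r)K,\qquad K^\flat=K-K^\sharp,\qquad K^\natural=(1-\chi(\cdot/\ell))K^\sharp,
\]
together with the weights
\[
m(x)=b^2|x|^{-3},\qquad h(x)=p^2N^{-1/2}(|x|+\ell)^{-2}.
\]
For $n=0,1,2$, assumption \eqref{K} gives
\begin{equation}\label{kernels}
\begin{gathered}
|\nabla^nK^\flat|\le C(|x|+r)^{-\alpha-n},\quad
\tfrac1N|\nabla^nK^\sharp|\le Cp\,m\,|x|^{1-n},\quad
|\nabla^nK^\natural|\le Cp^2(|x|+\ell)^{-2-n},\\
\tfrac1N|K^\natural|\le C_0N^{-1/2}h,\qquad \tfrac1N|K^\sharp-K^\natural|\le Cp\,\ell\, m .
\end{gathered}
\end{equation}
Thus the core $K^\sharp$ is bounded like a Coulomb force with the small charge $p^2$. This gain disappears at $\alpha=2$. We also use the usual two-point form of these bounds, for instance $\frac1N|K^\sharp(x)-K^\sharp(x')|\le Cp\,(m(x)+m(x'))|x-x'|$.

\section{Main estimates: Proof of Theorem \ref{traj}}\label{main}
Fix $R\ge2$ such that the characteristics issued from $\operatorname{supp}f^0$ satisfy $|\bar Z|\le R-1$ on $[0,T]$. Put $k=\lceil1/\kappa\rceil$ and $n_*=\lceil4/\eps\rceil$. Let $\Omega$ be the set of initial data with the following properties.
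\begin{itemize}
\item[(I1)] $f^0(z_i)\ge b^2$ for all $i$, and $|x_i-x_j|\ge1/N$ for all $i\ne j$.
\item[(I2)] Each $x_i$ is within $3R\ell$ of at most two other $x_j$.
\item[(I3)] For $s\le T$ and $|x|\le R$,
\[
\frac1N\sum_j(|x-\bar X_j(s)|+r)^{-\alpha-1}\le C,\qquad
\Big|\frac1N\sum_j\nabla K^\flat(x-\bar X_j(s))-\nabla E(s,x)\Big|\le Cp^2 .
\]
\end{itemize}
Conditions (I1) and (I2) fail with probability at most $C(Nb^2+N^{-1}+N^4\ell^9)$. In (I3) the summands are bounded by $Cr^{-3}$, and $|\nabla K^\sharp\star\rho|\le Cr^\beta=Cp^2$. Hoeffding's inequality on a grid of mesh $1/N$ shows that (I3) holds, for a suitable $C$, with probability at least $1-N^{-1}$. Hence $\PP(\Omega^c)\le Cp$.

For a pair $g$ and a time $t$, set $m_g(s)=m(X_g(s))$ and
\[
M_g=\int_0^tm_g(s)\ud s,\qquad H_g=\int_0^th(X_g(s))\ud s .
\]
The first quantity detects close encounters and the second detects slow ones. Let $\bar t_g$ and $\sigma_g^2$ be the mean and the variance of the probability measure $m_g(s)\ud s/M_g$ on $[0,t]$. A pair is \emph{linked} if $M_g>1$ or $H_g>1$. The connected components of the resulting graph are the \emph{clusters}, and a set of particles is \emph{closed} if it is a union of clusters. We further set
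\begin{gather*}
\Theta_j=1+p^{-3/4}\sum_{i\ne j}\big[(M_{ij}-1)_++(H_{ij}-1)_+\big],\\
L_{ij}=\frac1N\int_0^t\big[(|X_i-X_j|+\ell)^{-3}+(|X_i-\bar X_j|+\ell)^{-3}\big]\ud s .
\end{gather*}
Finally, let $\Pi$ be the projection on the ball of radius $C_0N^{-1/2}$ centered at $0$. For a curve $x(\cdot)$ put
\begin{gather*}
\phi_s(x)=\frac1N\int_0^sK^\flat(x)+\Pi\Big(\frac1N\int_0^sK^\natural(x)\Big),\\
\Delta(t)=\max_i\,\sup_{s\le t}\Big|\sum_{j\ne i}\phi_s(X_{ij})-\int_0^sE(s',X_i(s'))\ud s'\Big|.
\end{gather*}

We say that $z\in\Omega$ is \emph{good up to time $t$} if the solution exists on $[0,t]$ and the following conditions hold at each time of $[0,t]$.
\begin{itemize}
\item[(G1)] $|Z_i|\le R$ for all $i$.
\item[(G2)] Every cluster has at most $k$ particles.
\item[(G3)] $\sum_g(M_g-1)_+^2\,\sigma_g^2\le1$, and for every cycle $\mathcal C$ of the complete graph,
\[
\big(\min_{g\in\mathcal C}M_g-1\big)_+\ \max_{g,g'\in\mathcal C}|\bar t_g-\bar t_{g'}|\le1 .
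\]
\item[(G4)] $\sum_{j\ne i}\min(1,\Theta_jL_{ij})\le N^{\eps/2}$ for all $i$.
\item[(G5)] $\Delta\le\ell$.
\end{itemize}
Let $t^*$ be the supremum of such $t\le T$. By Lemma \ref{good} below, the particles stay $cb^2$ apart before $t^*$, so the solution extends past $t^*$. The quantities in (G3)--(G5) are continuous in time, and a pair linked at $t^*$ is linked slightly earlier. Hence $z$ is good up to $t^*$. The next two propositions show that no condition is saturated at that time.

\begin{Prop}\label{force}
For $z\in\Omega$ outside a set of probability $CN^{-1}$, we have $\Delta(t^*)\le\ell/2$.
\end{Prop}

\begin{Prop}\label{count}
For $z\in\Omega$ outside a set of probability $CN^{-\kappa/2}$, the following holds at time $t^*$. The inequalities in (G3) and (G4) are strict, and (G2) remains true when the pairs with $M_g=1$ or $H_g=1$ are also counted as linked.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{traj}]
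By Lemma \ref{good} iv), the inequality in (G1) is strict at $t^*$. Outside the exceptional sets, all five conditions therefore persist for a short time, unless $t^*=T$. Hence $t^*=T$, and the same lemma gives the second bound in \eqref{trajest}. It also gives
\[
\|Z_j-\bar Z_j\|\le C\ell+C\min(1,N^{-1/2}\Theta_j)\le C\ell+CN^{1/2}\min(1,\Theta_jL_{1j})
\]
for $j\ne1$, because $L_{1j}\ge c/N$ at time $T$. Summing over $j$ and using (G4) gives the first bound.
\end{proof}

\subsection{Good configurations and frames}
Set
\[
a_{ij}(s)=\frac1N(|X_{ij}(s)|+r)^{-\alpha-1},\qquad d_i(s)=\sup_{[0,s]}|Z_i-\bar Z_i|,
\]
and let $\cI$ be the set of particles which belong to a pair with $M_g\ge2$. Note that under (G1),
\begin{equation}\label{aij}
\int_0^ta_{ij}\le C\min(N^{-1/2},L_{ij}).
\end{equation}

\begin{lemma}\label{good}
Let $z$ be good up to time $t$. Then the following hold on $[0,t]$.

i) Let $\omega\equiv t$, or let $\omega(s)$ be a sum of at most $2k$ terms $|s-t_e|$ with $t_e\in[0,t]$. If $\int_0^tm_g\,\omega\le C$, then $|X_g(s)|\ge cb\,\omega(s)$. Moreover every pair satisfies
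\[
|X_g|\ge cb^2,\qquad \int_0^tm_g|X_g|\le C,\qquad M_g\le N^2.
\]

ii) $\sum_{j\neq i}\min(1,M_{ij})\le CN^{3\eps}$ for all $i$.

iii) If $S$ is closed, $|S|\le2k$ and $i\in S$, then
\[
\dot V_i=E(s,X_i)+\frac1N\sum_{j\in S\setminus\{i\}}K^\sharp(X_{ij})+q_i,\qquad\Big|\int_0^sq_i\Big|\le\Delta(s)+CN^{-1/2}.
\]

iv) $d_i(s)\le C\Delta(s)+CN^{-1/2}\Theta_i$ and $d_i(s)\le CN^{-\beta/5}$.

v) $\sum_{j\ne i}a_{ij}(s)\le C$ and $\sum_{j\in\cI\setminus\{i\}}\int_0^ta_{ij}\le C\delta$ for all $i$.
\end{lemma}

\begin{proof}
i) The curve $X_g$ is $2R$-Lipschitz. Let $y=|X_g(s)|$. If $y\ge t$, then $\omega(s)\le2ky$ and $1/N\le|X_g(0)|\le3Ry$. If $y<t$, then $|X_g|\le2y$ on a subinterval of $[0,t]$ of length $y/2R$ which contains $s$. The average of $\omega$ on this subinterval is at least $c(\omega(s)+y)$, so that $b^2y^{-2}(\omega(s)+y)\le C$. In both cases $y\ge cb\,\omega(s)$ and $y\ge cb^2$.

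This applies to every pair with $\omega(s)=|s-\bar t_g|$, because $\int m_g\omega\le M_g\sigma_g\le1+T$ by (G3). The same inequality bounds the part of $\int m_g|X_g|$ where $|X_g(s)|\le4R|s-\bar t_g|$. At the remaining times, $|X_g(s)|$ is comparable to $\bar y=|X_g(\bar t_g)|$ and $|s-\bar t_g|\le\bar y$. They contribute at most $Cb^2/\bar y\le C$. Finally $M_g\le Cb^{-2}\le N^2$.

ii) If $|X_{ij}|\ge\ell$ on $[0,t]$, then $M_{ij}\le8pL_{ij}$. Otherwise, either $t\ge\ell$ and $L_{ij}\ge c/(N\ell^2)=cN^{-2\eps}$, or $t<\ell$ and $|x_i-x_j|\le3R\ell$. We conclude by (G4) and (I2).

iii) For $j\notin S$ we have $H_{ij}\le1$, so the projection in $\phi_s(X_{ij})$ is inactive. These $j$ also have $M_{ij}\le1$. By ii), their total contribution through $K^\sharp-K^\natural$ is at most $Cp\ell N^{3\eps}\le CN^{-1/2}$. For each $j\in S$, the projected term in $\phi_s(X_{ij})$ is at most $C_0N^{-1/2}$.

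iv) Apply iii) and Gronwall's lemma, with $S$ the cluster of $i$. It remains to bound $\frac1N\int|K^\sharp(X_{ij})|$ for $j\in S$. By \eqref{kernels}, this is at most $CN^{-1/2}(H_{ij}+M_{ij})\le CN^{-1/2}\Theta_i$. Separating $|x|\ge N^{-1/4}$ from $|x|<N^{-1/4}$, we also have
\[
\tfrac1N|K^\sharp(x)|\le CN^{-1/2}+Cp^{-1}N^{-\beta/4}\,m(x)|x|,
\]
and i) gives the second bound.

v) The first bound follows from (I3), as $d_j\le r$. For $j\in\cI$ we have $\Theta_j\ge p^{-3/4}$, so $\int a_{ij}\le Cp^{3/4}\min(1,\Theta_jL_{ij})$ by \eqref{aij}. We conclude by (G4).
\end{proof}

\paragraph{Definitions} A \emph{frame} on a set $S$ of particles is a forest $F$ with vertex set $S$, together with a time $t_e\ge0$, called the \emph{anchor}, for each edge $e$. Isolated vertices count as trees. The root of a tree is its smallest label. The \emph{coordinates} of a solution in the frame are
\[
Y=\big((Z_i(0))_{i\text{ a root}},\ (Z_e(t_e))_{e\in F}\big)\in\R^{6|S|}.
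\]
We split $Y=(y,w)$, where $y=(y_e)=(X_e(t_e))$ and $w$ collects the other components.

If both particles of a pair $g$ lie in one tree, the \emph{path} of $g$ is the set of edges which join them, and
\[
\omega_g(s)=\sum_{e\in\operatorname{path}(g)}|s-t_e|.
\]
The frame is \emph{admissible} at time $t$ if its anchors lie in $[0,t]$, its trees have at most $2k$ vertices, and
\[
\int_0^tm_g\,\omega_g\le\Lambda:=2k(16+8T)+1
\]
for all pairs $g$ inside a tree. It \emph{fits} $z$ at time $t$ if $z$ is good up to $t$, the frame is admissible at $t$, and the vertex set of each tree is closed at $t$. In that case it also fits $z$ at every time between its last anchor and $t$.

An anchor $t_e\in[0,t]$ is \emph{central} if $(M_e-1)_+|t_e-\bar t_e|\le2$. Suppose that the anchors of a forest are drawn independently with densities $m_e/M_e$. Then Chebyshev's inequality and (G3) give
\begin{equation}\label{central}
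\text{all anchors are central with probability at least }3/4 .
\end{equation}

\begin{lemma}\label{admissible}
Let $z$ be good up to $t$. Consider a frame with central anchors whose trees have at most $2k$ vertices. Assume that $M_g\le2M_e$ whenever $M_g>8$ and $e\in\operatorname{path}(g)$. Then $\int_0^t m_g\omega_g\le\Lambda-1$ for all pairs inside a tree.
\end{lemma}
\begin{proof}
The case $M_g\le8$ is clear. Otherwise, apply (G3) to $g$ and, if $g$ is not an edge, to the cycle formed by $g$ and its path. For $e\in\operatorname{path}(g)$ we obtain
\[
\int m_g|s-t_e|\ud s\le M_g\big(\sigma_g+|\bar t_g-\bar t_e|+|\bar t_e-t_e|\big)\le4(1+1+2).\qedhere
\]
\end{proof}

The \emph{standard tree} of a cluster is built as follows. First go through its pairs with $M_g>1$ in decreasing order of $M_g$. Then go through its pairs with $H_g>1$ in decreasing order of $H_g$. Keep a pair whenever it joins two components of the forest built so far. Let $F_1$ and $F_2$ be the edges kept in the first and in the second round. Then:
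\begin{itemize}
\item if $M_g>1$, then $M_e\ge M_g$ for all $e\in\operatorname{path}(g)$, and this path lies in $F_1$;
\item if $H_g>1$ and $e\in F_2\cap\operatorname{path}(g)$, then $H_e\ge H_g$.
\end{itemize}
By Lemma \ref{admissible}, a standard tree with central anchors fits $z$.

We record two facts about a family $\zeta_i=(\xi_i,\nu_i)$ with $\dot\xi_i=\nu_i$, indexed by an anchored tree with at most $2k$ vertices. Since $\xi_g=\sum_{e\in\operatorname{path}(g)}\pm\xi_e$,
\begin{equation}\label{path}
\Big|\xi_g(s)-\sum_{e\in\operatorname{path}(g)}\pm\xi_e(t_e)\Big|\le2\,\omega_g(s)\max_i\|\nu_i\|.
\end{equation}
Suppose moreover that $\dot\nu_i=B_i(s)\xi_i+q_i$ with $|B_i|\le C$. Gronwall's lemma, applied from the root outwards and in both directions of time, gives
\begin{equation}\label{tree}
\max_i\|\zeta_i\|\le C\Big(|\zeta_{\rm root}(0)|+\sum_e|\zeta_e(t_e)|+\sum_i\sup_s\Big|\int_0^sq_i\Big|\Big).
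\end{equation}

\begin{lemma}\label{compare}
Suppose that a frame consisting of one tree on $S$ fits both $z$ and $z'$ at time $t$. Then, on $[0,t]$,
\[
\max_{i\in S}\|Z_i-Z_i'\|\le C\big(\ell+|w-w'|+N^2|y-y'|\big).
\]
\end{lemma}
\begin{proof}
Let $\zeta_i=Z_i-Z_i'$, and subtract the equations of Lemma \ref{good} iii). By \eqref{path}, admissibility and $M_g\le N^2$,
\begin{equation}\label{core}
\frac1N\int_0^t|K^\sharp(X_{ij})-K^\sharp(X_{ij}')|\le Cp\int_0^t(m_{ij}+m_{ij}')|\xi_{ij}|\le Cp\big(N^2|y-y'|+\max_{i'\in S}\|\zeta_{i'}\|\big).
\end{equation}
Insert this in \eqref{tree} and absorb the last term.
\end{proof}

\subsection{The force: Proof of Proposition \ref{force}}
{\em Step I: A finite family of curves.} Let $z$ be good up to $t$ and fix a particle $i$. Take the standard tree of its cluster with the anchors $\bar t_e$. Round these anchors and $t$ down to multiples of $N^{-3}$. Since $M_g\le N^2$, the rounded frame fits $z$ at the rounded time. Record the tree, the rounded times, and the cube of a grid of mesh $N^{-3}$ which contains $Y$.

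There are at most $N^C$ possible records. For each one that occurs, choose one configuration producing it. Keep the trajectories of the particles of its tree, extended as constants after the rounded time. This gives a deterministic family $\Gamma$ of at most $N^C$ curves which are $R$-Lipschitz and bounded by $R$. By Lemma \ref{compare}, for every $z\in\Omega$ and every $i$, there is $\gamma\in\Gamma$ with
\begin{equation}\label{net}
|X_i-\gamma|\le C\ell\quad\text{on }[0,t^*].
\end{equation}

\smallskip
{\em Step II: Concentration along these curves.} For $\gamma\in\Gamma$ let $J=\int_0^T|\gamma-\bar X_1|^{-\alpha}\ud s$. We claim that $\EE J^2\le C$. If $|s-s'|$ is below a small constant and the position at time $s$ is fixed, the map $\bar V(s)\mapsto\bar X(s')/(s'-s)$ is uniformly bi-Lipschitz. As $f$ is bounded with compact support and $\gamma$ is Lipschitz,
\[
\EE\big[|\gamma(s)-\bar X_1(s)|^{-\alpha}|\gamma(s')-\bar X_1(s')|^{-\alpha}\big]\le C\int_{|x|\le2R}|x|^{-\alpha}(|x|+|s-s'|)^{-\alpha}\ud x .
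\]
The integral of the right-hand side in $s'$ is at most $C\int_{|x|\le2R}|x|^{1-2\alpha}\ud x<\infty$. The claim follows by cutting $[0,T]$ into finitely many short intervals.

The variables $\phi_s(\gamma-\bar X_j)$ are independent. They are bounded by $CN^{-1/2}$ and their second moments are at most $CN^{-2}$. Removing $\Pi$ changes their mean by at most $CN^{1/2}N^{-2}\,\EE J^2$, and $|(K^\sharp-K^\natural)\star\rho|\le Cp^2\ell$. Therefore $N\,\EE\,\phi_s(\gamma-\bar X_1)=\int_0^sE(\cdot,\gamma)+O(N^{-1/2})$. We apply Bernstein's inequality and take a union bound over $\Gamma$ and over a grid of times of mesh $N^{-2}$. With probability at least $1-CN^{-1}$,
\begin{equation}\label{conc}
\Big|\sum_j\phi_s(\gamma-\bar X_j)-\int_0^sE(\cdot,\gamma)\Big|\le CN^{-1/2+\eps/2}\qquad\text{for all }\gamma\in\Gamma,\ s\le T.
\end{equation}

\smallskip
{\em Step III: Return to the particles.} Fix $i$ and $s\le t^*$, and take $\gamma$ as in \eqref{net}. Let $\mathcal E(s,x)=\frac1N\sum_jK^\flat(x-\bar X_j(s))-E(s,x)$. The expression in $\Delta$ differs from the one in \eqref{conc} by $O(N^{-1/2})$, which accounts for $j=i$, and by three further terms.

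The first is $\int_0^s[\mathcal E(\cdot,X_i)-\mathcal E(\cdot,\gamma)]$. It is $O(p^2\ell)$ by (I3).

The second is $\frac1N\sum_{j\ne i}\int_0^s[K^\flat(X_i-X_j)-K^\flat(X_i-\bar X_j)]$. By Lemma \ref{good} iv), v) and \eqref{aij}, it is bounded by
\[
C\sum_{j\ne i}\int_0^sa_{ij}\,d_j\le C\int_0^s\Delta+CN^{-1/2}\sum_{j\ne i}\min(1,\Theta_jL_{ij}).
\]

The third is the sum over $j\ne i$ of the differences between the projected terms of $\phi_s(X_i-X_j)$ and of $\phi_s(\gamma-\bar X_j)$. Since $\ell+d_j\le C\ell\,\Theta_j$, each difference is at most
\[
C\min\big(N^{-1/2},\,p^2\ell\,\Theta_jL_{ij}\big)\le CN^{-1/2}\min(1,\Theta_jL_{ij}).
\]

By (G4) we obtain $\Delta(s)\le CN^{-1/2+\eps/2}+C\int_0^s\Delta$. Gronwall's lemma gives $\Delta(t^*)\le\ell/2$. \qed

\subsection{The law of the encounter parameters}
We come to the main estimate. It holds at all scales, in particular far below the accuracy $\ell$ of the mean field approximation.

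\begin{theorem}\label{density}
Let $\cF$ be a frame on a set $S$ of at most $2k(n_*+1)$ particles, and let $t\le T$ be its last anchor ($t=0$ if there is no edge). For every Borel set $B\subset\R^{6|S|}$,
\[
\PP\big(\cF\text{ fits }z\text{ at time }t,\ Y\in B\big)\le C\,|B|,
\]
where $C$ does not depend on $\cF$.
\end{theorem}

If $t=0$, then $Y$ is a linear function of $(z_i)_{i\in S}$ with determinant $\pm1$, and the result is clear. So let $t>0$. Let $\cA$ be the set of data which $\cF$ fits at time $t$, and let $O$ be the complement of $S$. In this subsection all quantities refer to the interval $[0,t]$.

\paragraph{A random frame for the other particles} We need a frame on $O$ whose choice is insensitive to small changes of the trajectories, so we choose it at random. Let $\lambda=\log^2N$. Given any collision-free trajectories $X=(X_j)_{j\in O}$, draw a frame $\cG=(F,(t_e))$ on $O$ with density
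\[
\pi(\cG\,|\,X)=\frac1{\mathcal Z}\prod_{e\in F}\Big(\frac{M_e}4\Big)^{\lambda}\,\frac{m_e(t_e)}{M_e},\qquad \mathcal Z=\sum_{F\text{ forest}}\ \prod_{e\in F}\Big(\frac{M_e}4\Big)^\lambda .
\]
The reference measure $\mathrm d\cG$ is the counting measure in $F$ times the Lebesgue measure on $[0,t]^F$. Call $\cG$ \emph{balanced} if its anchors are central and
\begin{itemize}
\item $M_e\ge2$ for every edge $e$;
\item $M_g\le8$ for every pair $g\subset O$ which is not inside a tree;
\item $M_g\le2M_e$ whenever $e\in\operatorname{path}(g)$.
\end{itemize}
If one of these three conditions fails, then deleting $e$, adding $g$, or exchanging $e$ for $g$ multiplies the weight of the forest by at least $2^\lambda$. Each operation is at most $N^4$-to-one. With \eqref{central}, we see that for $z\in\cA$ the frame $\cG$ is balanced with probability at least $1/2$.

Let $\cA_\cG$ be the set of $z\in\cA$ for which $\cG$ is balanced. For such $z$, the frame $\cF\cup\cG$ on all $N$ particles is admissible, by (G2) and Lemma \ref{admissible}. Put $\omega_g\equiv t$ for pairs which are not inside one of its trees. These pairs have $M_g\le8$. Lemma \ref{good} i), ii) then give, for all $i$ and $g$,
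\begin{equation}\label{full}
\sum_{j\ne i}\int_0^tm_{ij}\,\omega_{ij}\le CN^{3\eps},\qquad |X_g(s)|\ge cb\,\omega_g(s).
\end{equation}

Call a family $\zeta_i=(\xi_i,\nu_i)$, $1\le i\le N$, with $\dot\xi_i=\nu_i$ \emph{constrained} if its coordinates in $\cF\cup\cG$ vanish. Let $u_i$ be the maximum of $\|\zeta_j\|$ over the tree of $i$. For a constrained family,
\begin{equation}\label{constrained}
|\xi_{ij}(s)|\le C\,\omega_{ij}(s)\,(u_i+u_j)\le C\,\frac{u_i+u_j}b\,|X_{ij}(s)|.
\end{equation}
Inside a tree the first inequality is \eqref{path}. For the other pairs it follows from $|\xi_i|\le Ctu_i$, which holds because the roots start from $0$.

\begin{lemma}[Stability at fixed coordinates]\label{linear}
Let $z\in\cA_\cG$, and let $A_{ij}(s)$ be matrices with $|A_{ij}|\le C(a_{ij}+pm_{ij})$. Let $I$ be a set which contains all non-isolated vertices of $\cF\cup\cG$ and satisfies $\sum_{i\in I\setminus\{j\}}\int a_{ij}\le C\delta$ for all $j$. If $\zeta$ is constrained and
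\begin{equation}\label{lin}
\dot\nu_i=\sum_{j\ne i}A_{ij}\,\xi_{ij}+q_i,
\end{equation}
where the $q_i$ are integrable functions or finite measures, then
\[
\sum_iu_i\le C\sum_i\int|q_i|,\qquad \sum_{i\in I}u_i\le C\delta\sum_i\int|q_i|+C\sum_{i\in I}\int|q_i| .
\]
The same holds if $a_{ij}$ and $m_{ij}$ are replaced by their sums over two configurations of $\cA_\cG$.
\end{lemma}

By Lemma \ref{good} v) and \eqref{aij}, the set of non-isolated vertices is always an allowed choice of $I$. For a single configuration, so is $S\cup\cI\cup\{j\}$ for any particle $j$.

\begin{proof}
Write $A_{ij}=A_{ij}^\flat+A^\sharp_{ij}$ with $|A^\flat_{ij}|\le Ca_{ij}$ and $|A^\sharp_{ij}|\le Cpm_{ij}$. Let $U=\sum_iu_i$ and $U_I=\sum_{i\in I}u_i$. By \eqref{full} and \eqref{constrained},
\[
\sum_{i\ne j}\int|A_{ij}^\sharp\xi_{ij}|\le CpN^{3\eps}U\le C\delta U .
\]
Apply \eqref{tree} to each tree contained in $I$, with $B_i=\sum_jA_{ij}^\flat$. The terms $A_{ij}^\flat\xi_j$ with $i\in I$ have total integral at most $C\delta U$. Hence
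\[
U_I\le C\delta U+C\sum_{i\in I}\int|q_i|.
\]
Outside $I$ we have $\zeta_i(0)=0$. Apply Gronwall's lemma to $\sum_i|\zeta_i(s)|$, using $\sum_ja_{ij}\le C$, and then use $\|\zeta_i\|\le|\zeta_i(0)|+\int|\dot\zeta_i|$. This gives $U\le C(U_I+\delta U+\sum_i\int|q_i|)$. Since $\delta\to0$, both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
{\em Step I: Change of variables.} Let $\Psi_\cG(z)=(Y,Y_O)$ be the coordinates in $\cF\cup\cG$. This map is $C^1$ on the open set of data whose solution exists on $[0,t]$. The linearized dynamics has the form \eqref{lin} with $q=0$, and so does the equation for the difference of two solutions issued from $\cA_\cG$. By Lemma \ref{linear}, $\Psi_\cG$ is injective on $\cA_\cG$ and its differential is invertible there. The probability to be estimated is therefore at most
\begin{equation}\label{cov}
2\int_B\ud Y\int\ud\cG\int_{\{Y_O:\ (Y,Y_O)\in\Psi_\cG(\cA_\cG)\}}\frac{\pi(\cG\,|\,X)\,\prod_{i=1}^Nf^0(z_i)}{|\det D\Psi_\cG(z)|}\ud Y_O .
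\end{equation}

Fix a value $Y$ taken on $\cA$. Let $(\gamma_i)_{i\in S}$ be the trajectories of the particles of $S$ in one configuration of $\cA$ with this value. By Lemma \ref{compare}, every other such configuration has $\|X_i-\gamma_i\|\le C\ell$ for $i\in S$. With $\tilde K=K^\flat+K^\natural$, introduce the \emph{reference system}
\begin{equation}\label{ref}
\ddot X_j'=\frac1N\sum_{i\in O\setminus\{j\}}K(X_j'-X_i')+\frac1N\sum_{i\in S}\tilde K(X_j'-\gamma_i),\qquad j\in O.
\end{equation}
It depends on $Y$, but not on $\cG$. Let $\Psi_\cG'(z')$ be the coordinates in $\cG$ of its solution with initial data $z'=(z_j')_{j\in O}$.

We shall prove that for every $z\in\cA_\cG$ with coordinates $(Y,Y_O)$, there is $z'$ with $\Psi'_\cG(z')=Y_O$ and
\begin{equation}\label{three}
\begin{gathered}
\prod_{j\in O}f^0(z_j)\le C\prod_{j\in O}f^0(z_j'),\qquad \pi(\cG\,|\,X)\le C\pi(\cG\,|\,X'),\\
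0<|\det D\Psi_\cG'(z')|\le C|\det D\Psi_\cG(z)| .
\end{gathered}
\end{equation}
This implies the theorem. Indeed, by the area formula for $\Psi'_\cG$, the two inner integrals in \eqref{cov} are then at most
\[
C\int\ud\cG\int\pi(\cG\,|\,X')\prod_{j\in O}f^0(z_j')\ud z'\le C,
\]
where $z'$ ranges over the data for which \eqref{ref} has a solution on $[0,t]$.

\smallskip
{\em Step II: Construction of $z'$.} We look for $Z_j'=Z_j+\zeta_j$, where $\zeta$ is constrained and $\zeta_i=0$ for $i\in S$. For $\vartheta\in[0,1]$ and $j\in O$, consider
\begin{align*}
\dot\nu_j={}&\frac1N\sum_{i\in O\setminus\{j\}}\big[K(X_{ji}+\xi_{ji})-K(X_{ji})\big]\\
&+\frac1N\sum_{i\in S}\big[\tilde K(X_j+\xi_j-\gamma_i)-\tilde K(X_j-\gamma_i)\big]+\vartheta q_j,
\end{align*}
where $q_j=\frac1N\sum_{i\in S}[\tilde K(X_j-\gamma_i)-K(X_j-X_i)]$. For $\vartheta=0$ it is solved by $\zeta=0$, and for $\vartheta=1$ it is \eqref{ref}.

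By \eqref{kernels}, $|q_j|\le C\ell\sum_{i\in S}(a_{ij}+pm_{ij})$. Here $M_{ij}\le1$ because $S$ is closed. For $I=S\cup\cI\cup\{j_0\}$ with any $j_0$, Lemma \ref{good} ii), v) give
\[
\sum_j\int|q_j|\le C\ell,\qquad\sum_{j\in I}\int|q_j|\le C\delta\ell .
\]
Suppose that a constrained solution satisfies
\begin{equation}\label{tube}
|\xi_j|\le\ell\quad\text{and}\quad|\xi_g|\le\tfrac12|X_g|\qquad\text{for all }j\in O,\ g\subset O .
\end{equation}
By the mean value theorem it solves a system \eqref{lin} with source $\vartheta q$, in which $A_{ij}=0$ for $i\in S$. Lemma \ref{linear} gives
\begin{equation}\label{shadow}
\sum_ju_j\le C\ell,\qquad \max_ju_j+\sum_{j\in\cI}u_j\le C\delta\ell\le CN^{-\kappa/4}\,b .
\end{equation}
By \eqref{constrained}, the inequalities \eqref{tube} are then strict. Lemma \ref{linear} also shows that the differential of the constraints with respect to $(\zeta_j(0))_{j\in O}$ is invertible at such a solution. The set of $\vartheta$ for which a constrained solution satisfying \eqref{tube} exists is thus open, by the implicit function theorem. It is closed by compactness, so it contains $1$.

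\smallskip
{\em Step III: The two densities.} We have $z_j'=z_j$ for $j\notin\cI$. The function $\sqrt{f^0}$ is Lipschitz and $\sqrt{f^0(z_j)}\ge b$. The first inequality in \eqref{three} therefore follows from \eqref{shadow}.

The factors $m_e(t_e)$ in $\pi$ are the same for $X$ and $X'$. The rest of $\log\pi$ is a function of the numbers $\log M_g$. The probability that $g$ is an edge of the random forest is at most $(M_g/4)^\lambda$, as one sees by deleting $g$. Hence the derivative of this function in $\log M_g$ is bounded in absolute value by
\[
\lambda\,\one_{g\in F}+\lambda\min\big(1,(M_g/4)^\lambda\big).
\]
By \eqref{constrained}, $|\log(M_{ij}'/M_{ij})|\le C(u_i+u_j)/b=o(1)$. The pairs with $M_g<2$ thus change $\log\pi$ by at most $\lambda N^2(3/4)^\lambda$. The other pairs have both ends in $\cI$, and each particle belongs to at most $k$ of them. By \eqref{shadow} they change $\log\pi$ by at most $C\lambda N^{-\kappa/4}$. This proves the second inequality.

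\smallskip
{\em Step IV: The two Jacobians.} Let $A_{ij}^0=\frac1N\nabla K(X_{ij})$, and
\[
A^1_{ij}=\begin{cases}\frac1N\nabla K(X'_{ij})&i,j\in O,\\ \frac1N\nabla\tilde K(X_i'-\gamma_j)&i\in O,\ j\in S,\\ 0&i\in S.\end{cases}
\]
For $\vartheta\in[0,1]$, write the homogeneous system \eqref{lin} with coefficients $(1-\vartheta)A^0+\vartheta A^1$ as $\dot\zeta=\mathbf A_\vartheta\zeta$, and let $\mathcal U(s',s)$ be its propagator. Let $\mathcal Y$ map a family of curves to its coordinates in $\cF\cup\cG$, and put $D_\vartheta=\mathcal Y[\mathcal U(\cdot,0)]$. By Lemma \ref{linear}, every $D_\vartheta$ is invertible.

We have $D_0=D\Psi_\cG(z)$. For $\vartheta=1$ the particles of $S$ move freely, so $D_1$ is block triangular and its block on $S$ has determinant $\pm1$. Hence $|\det D_1|=|\det D\Psi'_\cG(z')|$. By Duhamel's formula,
\begin{gather*}
\partial_\vartheta\log|\det D_\vartheta|=\int_0^t\operatorname{tr}\big[(\mathbf A_1-\mathbf A_0)(s)\,G(s)\big]\ud s,\\
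G(s)=\mathcal U(s,0)\,D_\vartheta^{-1}\,\mathcal Y\big[\one_{\cdot>s}\,\mathcal U(\cdot,s)\big].
\end{gather*}
The matrix $\mathbf A_1-\mathbf A_0$ maps positions to velocities. The trace therefore involves only the position part of $G(s)\mathbf e$, where $\mathbf e$ is a basis vector in the velocity of some particle $i$. For such $\mathbf e$, the family
\[
\zeta=\one_{\cdot>s}\,\mathcal U(\cdot,s)\mathbf e-\mathcal U(\cdot,0)D_\vartheta^{-1}\mathcal Y\big[\one_{\cdot>s}\,\mathcal U(\cdot,s)\mathbf e\big]
\]
is constrained, and it solves \eqref{lin} with a unit impulse at time $s$ as source. Its position part at time $s$ is that of $-G(s)\mathbf e$. Lemma \ref{linear} and \eqref{constrained} give $|\xi_{ij}(s)|\le C\omega_{ij}(s)$. Consequently,
\[
\Big|\log\frac{|\det D_1|}{|\det D_0|}\Big|\le C\sum_{i\ne j}\int_0^t|A^1_{ij}-A^0_{ij}|\,\omega_{ij}.
\]
The pairs which meet $S$ contribute at most $C$, by \eqref{full} and Lemma \ref{good} v). For $i,j\in O$, with $u_i$ as in Step II, \eqref{kernels} and \eqref{constrained} give
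\[
|A_{ij}^1-A^0_{ij}|\le C(u_i+u_j)\big(a_{ij}/r+p\,m_{ij}/b\big).
\]
These pairs contribute at most $C\ell(r^{-1}+pN^{3\eps}/b)\le C$. This completes the proof of \eqref{three}.
\end{proof}

\subsection{Counting encounters: Proof of Proposition \ref{count}}
Theorem \ref{density} controls the encounters which are edges of a frame. The next lemma controls additional encounters, at the resolution $\ell$.

Consider a frame on at most $2k(n_*+1)$ particles, with trees numbered $0,\dots,n$, and a particle $i$ of tree $0$. We form a vector $o$ of \emph{observations} as follows.
\begin{itemize}
\item In each tree, choose a set $\cP$ of pairs whose paths have no edge in common, and of which at most one is not an edge. For $g\in\cP$ choose a time $s_g$ with $\omega_g(s_g)>0$, and observe $o_g=X_g(s_g)/\omega_g(s_g)$.
\item In each tree other than tree $0$, choose a particle $j$ and a time $s_j$. Observe either $X_j(s_j)-X_i(s_j)$ or $\bar X_j(s_j)-X_i(s_j)$.
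\end{itemize}

\begin{lemma}\label{geometry}
Let $t\le T$ be the last of the anchors and observation times. For every Borel function $\Phi\ge0$,
\[
\EE\big[\one_{\{\text{the frame fits $z$ at time $t$}\}}\,\Phi(y,o)\big]\le C\iint\sup_{|o'-o|\le\ell}\Phi(y,o')\ud o\ud y,
\]
where $C$ does not depend on the frame or on the times.
\end{lemma}

\begin{proof}
{\em Step I: Reduction to one tree.} Consider one tree and fix $y$. Let $\hat o\in\R^{d}$ consist of the $o_g$ for $g\in\cP$ and, possibly, of one position $X_j(s_j)$ or $\bar X_j(s_j)$. We claim that
\begin{equation}\label{claim}
\big|\{w:\ \text{some $z$ fitted at time $t$ has coordinates $(y,w)$ and $\hat o\in Q$}\}\big|\le C\ell^{d}
\end{equation}
for every ball $Q$ of radius $C\ell$. (Sets of this kind are projections of Borel sets, so they are Lebesgue measurable.)

This implies the lemma. Cut the space of observations into cubes of diameter $\ell$. By Lemma \ref{compare}, the coordinates of tree $0$ determine the trajectory $X_i$ up to $C\ell$. Apply \eqref{claim} first to the trees $1,\dots,n$ and then to tree $0$. For fixed $y$, the set of $w$ compatible with a given cube then has measure at most $C$ times the volume of the cube. It remains to apply Theorem \ref{density} and to sum over the cubes.

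\smallskip
{\em Step II: Linearization.} The possible values of $w$ are bounded. We may therefore restrict $w$ to a cube whose side is a small constant. Fix a fitted configuration $z^\circ$ with the given $y$ and with $w^\circ$ in this cube. Let $\mathcal J$ be the space of families $(\xi_i)$ of Jacobi fields along the characteristics $\bar X_i^\circ$ such that $\xi_e(t_e)=0$ for all edges. By \eqref{tree}, the coordinate $w$ identifies $\mathcal J$ with the space of $w$, with uniform bounds in both directions.

Let $z,z'$ be two fitted configurations with the given $y$ and with $w,w'$ in the cube. By Lemmas \ref{good} iv) and \ref{compare}, their trajectories and their characteristics are uniformly close to the $\bar X_i^\circ$. We use Lemma \ref{good} iii), \eqref{core}, \eqref{tree} and the uniform continuity of $\nabla E$. They show that $(Z_i-Z_i')$ differs from the element of $\mathcal J$ with coordinate $w-w'$ by at most $C\ell+\theta|w-w'|$. Here $\theta$ is as small as we wish if the cube is small and $N$ is large. The same holds for $\bar Z_j-\bar Z_j'$, which has the same initial value as $Z_j-Z'_j$ and solves the same linear equation up to such an error. By \eqref{path},
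\[
\big|\hat o-\hat o'-\mathcal L(w-w')\big|\le C\ell+C\theta|w-w'|,
\]
where $\mathcal L:\mathcal J\to\R^d$ is the linear map with components $\xi_g(s_g)/\omega_g(s_g)$ and $\xi_j(s_j)$.

We show below that $\mathcal L$ has a uniformly bounded right inverse. On each affine subspace parallel to $(\ker\mathcal L)^\perp$, we then have $|w-w'|\le C(\ell+|\hat o-\hat o'|)$. These subspaces have dimension $d$, so \eqref{claim} follows from Fubini's theorem.

\smallskip
{\em Step III: The right inverse.} For Jacobi fields with $\xi(s)=0$, consider the matrix $\dot\xi(s)\mapsto\xi(s')/(s'-s)$, extended by the identity at $s'=s$. It is continuous in $s$, $s'$ and the characteristic. It is invertible because there are no conjugate points, and by compactness its inverse is bounded. Hence:
\begin{equation}\label{twopoint}
\begin{gathered}
\text{for all $s\ne s'$ and $a,a'\in\R^3$ there is a Jacobi field with}\\
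\xi(s)=a,\quad\xi(s')=a',\quad \|(\xi,\dot\xi)\|\le C\Big(|a|+\frac{|a-a'|}{|s-s'|}\Big).
\end{gathered}
\end{equation}

Prescribe $\xi_j(s_j)=a$ and $\xi_g(s_g)=\omega_g(s_g)c_g$ for $g\in\cP$, with $|a|,|c_g|\le1$. If no position is observed, take any $j$ and $a=0$. Choose a bounded Jacobi field $\xi_j$ with the prescribed value, and proceed along the tree away from $j$. Across an edge $e\notin\cP$, give the new field the same value and derivative at $t_e$ as the previous one. Across an edge $e\in\cP$, use \eqref{twopoint} at the times $t_e$ and $s_e$.

There is one exception. Suppose that $g\in\cP$ is not an edge, and let $i_0$ be the first vertex of its path that we reach. The pair $g$ and its path form a cycle $i_0,i_1,\dots,i_q,i_{q+1}=i_0$. Attach to the pair $\{i_\nu,i_{\nu+1}\}$ the time $\tau_\nu$ equal to its anchor, or to $s_g$ if this pair is $g$. At time $\tau_\nu$ the two fields must differ by $0$, or by $\pm\omega_g(s_g)c_g$ for the pair $g$.

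Choose $\mu\in\{1,\dots,q\}$ which maximizes $|\tau_\mu-\tau_{\mu-1}|$. This maximum is comparable both to $\omega_g(s_g)$ and to the diameter of $\{\tau_0,\dots,\tau_q\}$. Starting from $i_0$, go around the cycle in both directions and define all fields except $\xi_{i_\mu}$. At each step impose the required difference of values and equal derivatives. The two values now required of $\xi_{i_\mu}$, at $\tau_{\mu-1}$ and at $\tau_\mu$, differ by at most $C\omega_g(s_g)$. So \eqref{twopoint} provides a bounded field. We then continue along the remaining edges as before. This gives a uniformly bounded element of $\mathcal J$ with the prescribed image.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
All quantities are evaluated at $t^*$, and all expectations are restricted to $\Omega$.

\smallskip
{\em Step I: The cost of an edge.} Give a standard tree the weight
\[
W=\prod_{e\in F_1}M_e\prod_{e\in F_2}H_e^2\ge1 .
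\]
By \eqref{central},
\begin{equation}\label{weight}
W\le2\int\prod_{e\in F_1}m(y_e)\ud t_e\prod_{e\in F_2}h(y_e)\,h(X_e(s_e))\ud t_e\ud s_e,
\end{equation}
where all times lie in $[0,t^*]$ and the anchors $t_e$ are central. For such times the frame fits $z$ at $t^*$, and so at every earlier time after its last anchor. To bound an expectation, we may thus fix the labelled tree, the splitting $F_1\cup F_2$ and the times, apply Lemma \ref{geometry} with $F_2\subset\cP$, and then integrate the times over $[0,T]$.

Each edge brings at most $CN$ choices, for a new particle and its place in the tree. Including this factor, an edge of $F_1$ costs
\begin{equation}\label{cost1}
CN\int_{cb^2\le|y|\le2R}m(y)\ud y\le Cp\log N .
\end{equation}

Next consider a factor $h(X_g(s))$ with $g\in\cP$. Write $\omega=\omega_g(s)$ and $y_g=\sum_{e\in\operatorname{path}(g)}\pm y_e$. By \eqref{path}, $X_g(s)=\omega\,o_g$ lies within $2R\omega$ of $y_g$. Also, $h$ changes by a bounded factor under translations of size $C\ell$. The integral over $o_g$ in Lemma \ref{geometry} is therefore at most $Cp^2N^{-1/2}(|y_g|+\omega+\ell)^{-2}$. After integration in $s$, the factor costs
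\begin{equation}\label{cost2}
Cp^2N^{-1/2}(|y_g|+\ell)^{-1}\le C .
\end{equation}
In particular an edge of $F_2$ costs $Cp^4\int_{|y|\le2R}(|y|+\ell)^{-3}\ud y\le Cp^4\log N$. So every edge costs at most $Cp\log N$.

\smallskip
{\em Step II: Condition (G2).} Suppose that the enlarged graph has a component with more than $k$ vertices. Adding clusters one at a time, we find a closed set $S$ with $k<|S|\le2k$ which is connected in this graph. Join the standard trees of its clusters by edges with $M_e=1$, placed in $F_1$, or with $H_e=1$, placed in $F_2$. Lemma \ref{admissible}, the bound $W\ge1$ and \eqref{weight} still apply. By Step I, this event has probability at most $CN(p\log N)^k\le N^{-1/2}$.

\smallskip
{\em Step III: Condition (G3).} For a cluster $S$ with its standard tree, set
\[
Q_S=\min_{(t_e)}\sum_{g\subset S,\ M_g>1}M_g\int_0^{t^*}m_g\,\omega_g^2,\qquad Q=\sum_SQ_S .
\]
For $e\in\operatorname{path}(g)$ we have $M_g^2(\sigma_g^2+|\bar t_g-t_e|^2)\le M_g\int m_g\omega_g^2$. So the first quantity in (G3) is at most $Q$.

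Now let $\mathcal C$ be a cycle with $\underline M=\min_{\mathcal C}M_g>1$. It lies in one cluster. If the paths of $g,g'\in\mathcal C$ share an edge, then $|\bar t_g-\bar t_{g'}|\le2\sqrt Q/\underline M$. Any two pairs of $\mathcal C$ are joined by a chain of such overlaps. Indeed, the paths of all pairs of $\mathcal C$ add up to zero modulo $2$. If $\mathcal C$ split into two nonempty parts without overlap, the paths of each part would add up to zero. Each part would then have only even degrees, which is impossible for a nonempty proper subset of a cycle. The second quantity in (G3) is thus at most $2k\sqrt Q$. We conclude that equality in (G3) forces $Q\ge1/(4k^2)$.

Let us bound $\EE Q$. There are at most $kN$ pairs with $M_g>1$, and $M_g\le N^2$. So the times where $\omega_g<N^{-3}$ contribute at most $k/N$. For the other times, bound the prefactor $M_g$ by $W$, and bound the minimum by the average over the anchors in \eqref{weight}. The path of $g$ lies in $F_1$, so we may take $\cP=F_2\cup\{g\}$. By Lemma \ref{good} i),
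\[
m_g\,\omega_g^2=b^2\omega_g^{-1}|o_g|^{-3},\qquad cb\le|o_g|\le2RN^3 .
\]
The integral over $o_g$ in Lemma \ref{geometry} is at most $Cb^2\omega_g^{-1}((\ell/b)^3+\log N)$. The integral of $\omega_g^{-1}$ over the times where $\omega_g\ge N^{-3}$ is at most $C\log N$. There are $N$ choices for a first particle, and the tree has at least one edge. Hence
\[
\EE Q\le\frac kN+CN\cdot p\log N\cdot b^2(\ell/b)^3\log N\le CN^{-\kappa+3\eps}\log^2N\le CN^{-\kappa/2}.
\]
By Markov's inequality, equality in (G3) has probability at most $CN^{-\kappa/2}$.

\smallskip
{\em Step IV: Condition (G4).} Let
\[
\Sigma=\sum_{i,j_1,\dots,j_{n_*}}\ \prod_{\nu=1}^{n_*}\Theta_{j_\nu}L_{ij_\nu},
\]
where the sum runs over particles which lie in $n_*+1$ different clusters. If equality holds in (G4), then $\Sigma\ge(N^{\eps/2}-n_*k)^{n_*}\ge cN^2$.

To bound $\EE\Sigma$, use the frame made of the standard trees of these clusters, with $i$ in tree $0$. For tree $0$ we insert the weight $W\ge1$. If $j$ is isolated, then $\Theta_j=1$. Otherwise, the two properties of the standard tree give
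\[
\Theta_j\le Cp^{-3/4}\,W\Big(1+\sum_{g:\ \operatorname{path}(g)\subset F_1}H_g\Big).
\]
A term $H_g$ is handled by adding $g$ to $\cP$, at the cost \eqref{cost2}. Summed over all trees which contain a given $j$, the factor $\Theta_j$ thus costs at most $1+Cp^{-3/4}\,p\log N\le2$.

The factor $L_{ij}$ is the time integral of a function of the position observations. Including the $N$ choices of $j$, it costs at most $C\int_{|o|\le3R}(|o|+\ell)^{-3}\ud o\le C\log N$. With the $N$ choices of $i$, we get $\EE\Sigma\le CN(\log N)^{n_*}$. Equality in (G4) therefore has probability at most $N^{-1/2}$.
\end{proof}

\section{Appendix: Proof of Proposition \ref{conj}}
Since $K\in W^{1,1}_{loc}$, the classical iteration along characteristics gives a regular solution for a short time. It can be continued as long as $\|\rho\|_\infty$ stays bounded. If a Jacobi field vanishes at two times $s_1<s_2$ in $[0,T]$, then Wirtinger's inequality on $[s_1,s_2]$ gives
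\[
\int|\dot\xi|^2=-\int\xi\cdot\nabla E\,\xi\le\frac{T^2\|\nabla E\|_\infty}{\pi^2}\int|\dot\xi|^2 .
\]
This proves i).

For ii) we follow the dispersion argument of Bardos and Degond \cite{BD}. Suppose that, on some interval $[0,T]$,
\begin{equation}\label{boot}
\|E\|_\infty\le1,\qquad\int_0^Ts\,\|\nabla E(s)\|_\infty\ud s\le\tfrac12 .
\end{equation}
Let $|\ddot\xi|\le\|\nabla E(s)\|_\infty|\xi|$ on $[s_1,s_2]\subset[0,T]$, with $\xi(s_2)=0$, and put $\mu=\sup|\xi(s)|/(s_2-s)$. The Dirichlet Green function of this interval is at most $s'(s_2-s)/(s_2-s_1)$ at $(s,s')$. Hence $\mu\le|\xi(s_1)|/(s_2-s_1)+\mu/2$, and so
\[
|\dot\xi(s_2)|\le\mu\le\frac{2|\xi(s_1)|}{s_2-s_1}.
\]
This excludes conjugate points.

Apply the same inequality on $[0,t]$ to the difference of two characteristics which are issued from $\operatorname{supp}f^0$ and meet at time $t$. It shows that the support of $f(t,x,\cdot)$ has diameter at most $C/t$. For $t\le1$ this diameter is also bounded, because $|E|\le1$. Thus $\|\rho(t)\|_\infty\le C(1+t)^{-3}$, where $C$ depends only on $f^0$. Interpolating with $\|\rho\|_{L^1}=1$, we get
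\[
\|E(t)\|_\infty\le CC_K(1+t)^{-\alpha},\qquad\|\nabla E(t)\|_\infty\le CC_K(1+t)^{-\alpha-1},
\]
where $C$ now depends only on $f^0$ and $\alpha$. Since $\alpha>1$, both bounds in \eqref{boot} improve by a factor $2$ when $C_K$ is small, independently of $T$. By continuity, the solution is global and \eqref{boot} holds for all $T$. \qed

\end{document}
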